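\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{define}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\eps}{\epsilon}

\title{On fooling polynomial threshold functions of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator that $\eps$-fools every polynomial threshold function of degree $d$ on $\bits^n$ with a seed of length $(d/\eps)^{O(1)}\log n$. We go beyond earlier work in two respects.
\begin{enumerate}
\item The seed length is polynomial in the degree, so the generator is nontrivial up to degree $n^{\Omega(1)}$. Such a bound was known for Gaussian inputs~\cite{KM22}. For Boolean inputs, the generators of~\cite{MZ13,Kan17,KL18} give nothing once $d$ reaches $\log n$.
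\item For polynomials with integer coefficients of total size $W$, every $(d\log(2W)/\eps)^{O(1)}$-wise independent distribution works. For Gaussian inputs, matching $\widetilde O(d^7/\eps^4)$ moments is enough, whatever the coefficients. The earlier bounds~\cite{Kan11a,Kan17} were at least exponential in $d$.
\end{enumerate}
The proof starts from a tool developed for depth 4 arithmetic circuits~\cite{KLSS14,KS14}: the space of multilinear shifts of a polynomial, taken at a degree slightly below half the number of variables.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{polynomial threshold function} (PTF) of degree $d$ is the indicator of a set $\{x\in\bits^n : p(x)>0\}$, where $p$ is a real polynomial of degree at most $d$. A random string $X$ \emph{$\eps$-fools} this function if
\[
|\Pr[p(X)>0]-\Pr[p(U)>0]|\le\eps,
\]
where $U$ is uniform on $\bits^n$. A pseudorandom generator for the class samples, from a short seed, one such $X$ that works for all $p$. By a counting argument, a seed of length $O(d\log n+\log(1/\eps))$ is enough. Finding explicit generators that come close to this is a basic problem of unconditional derandomization.

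\paragraph{Bounded independence:} The simplest candidates are the $k$-wise independent distributions, which need $O(k\log n)$ random bits. Diakonikolas et al.~\cite{DGJSV10} showed that $k=\widetilde O(\eps^{-2})$ suffices for $d=1$. Diakonikolas, Kane and Nelson~\cite{DKN10} showed that $k=\eps^{-O(1)}$ suffices for $d=2$. Kane~\cite{Kan11a,Kan17} extended this to every constant degree, for Boolean and for Gaussian inputs. In his bounds the exponent of $1/\eps$ grows with $d$.

\paragraph{Generators for Boolean inputs:} Meka and Zuckerman~\cite{MZ13} obtained seed length $(d/\eps)^{O(d)}\log n$. Kane~\cite{Kan17} made the exponent of $1/\eps$ an absolute constant, at the price of a factor growing very quickly with $d$. Kabanets and Lu~\cite{KL18} obtained seed length $\exp(O(\sqrt{d\log n}))$ for constant error. A much better dependence on $\eps$ is known in degrees one and two~\cite{GKM15,KR18}.

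\paragraph{Generators for Gaussian inputs:} Here the dependence on $d$ is better understood. It was exponential in the generator of Kane~\cite{Kan11b}. O'Donnell, Servedio and Tan~\cite{OST20} made it quasipolynomial, and Kelley and Meka~\cite{KM22} obtained seed length $(d/\eps)^{O(1)}\log n$. These generators add up many independent samples from a moment matching distribution.

\medskip
These works leave two questions open.
\begin{itemize}
\item {\bf Dependence on the degree:} Is there a generator for Boolean inputs with seed length $(d/\eps)^{O(1)}\log n$? The usual way to pass from Gaussian to Boolean inputs is to combine a regularity lemma with the invariance principle, and this costs a factor exponential in $d$. The Boolean class is also much richer. For instance, it contains every DNF of width $d$.
\item {\bf The amount of independence:} Does bounded independence alone, with $k$ polynomial in $d$ and $1/\eps$, suffice? This was not known even for Gaussian inputs.
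\end{itemize}

\subsection{Our results}

We answer the first question in full. We answer the second for Gaussian inputs, and for Boolean inputs when the coefficients are not too large. Throughout, $d\ge1$, $n\ge 2$ and $0<\eps\le1/2$, and all implied constants are absolute.

We begin with a statement about bounded independence that allows a margin $\tau$. Its cost is only polylogarithmic in $1/\tau$, and this is what makes it useful for the general case.

\begin{thm}\label{thm:margin}
Let $0<\tau\le1/2$ and $\Lambda=d\ln(2d/\eps)+\ln(1/\tau)$. There is an integer $k(d,\eps,\tau)=O(d^2\Lambda^5/\eps^4)$ with the following property. If $p$ is a real polynomial of degree at most $d$ with $\E[p(U)^2]\le1$, and $X$ is $k(d,\eps,\tau)$-wise independent, then
\[
\Pr[p(X)>0]\ \ge\ \Pr[p(U)>\tau]-\eps .
\]
\end{thm}

A polynomial on the cube can be arbitrarily smaller than its norm on most inputs, so Theorem~\ref{thm:margin} does not by itself cover all PTFs. We deal with such polynomials by random restrictions.

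\begin{thm}[Main Theorem]\label{thm:main}
There is a generator, computable in time polynomial in $n$, $d$ and $1/\eps$, that $\eps$-fools all PTFs of degree $d$ on $\bits^n$ and has seed length
\[
O\!\left(d^7\eps^{-4}\log^5(2d/\eps)\cdot\log n\right)+(d/\eps)^{O(1)} .
\]
\end{thm}

Theorem~\ref{thm:margin} also has the following two consequences.

\begin{cor}[Bounded weights]\label{cor:weights}
Let $p$ have degree at most $d$ and integer coefficients whose absolute values sum to at most $W$, where $W\ge1$. Its PTF is $\eps$-fooled by every $k$-wise independent distribution, for some $k=O(d^2\eps^{-4}(d\log(2d/\eps)+\log W)^5)$.
\end{cor}

\begin{cor}[Gaussian inputs]\label{cor:gauss}
There is $k=O(d^7\eps^{-4}\log^5(2d/\eps))$ with the following property. Let $Y$ be a standard Gaussian vector in $\mathbb R^n$, and let $X$ have the same moments as $Y$ up to total degree $k$. Then $|\Pr[p(X)>0]-\Pr[p(Y)>0]|\le\eps$ for every real polynomial $p$ of degree at most $d$.
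\end{cor}

No attempt has been made to optimize the exponents. The one in the additive term of Theorem~\ref{thm:main} is large.

\subsection{Organisation of the paper}

Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:tail} contains the dimension count on which the rest depends. We prove Theorem~\ref{thm:margin} and its corollaries in Section~\ref{sec:margin}. Sections~\ref{sec:gen} and~\ref{sec:calc} give a generator with seed length $(d\log n/\eps)^{O(1)}$, from which Section~\ref{sec:reduce} derives Theorem~\ref{thm:main}. Section~\ref{sec:open} lists open problems.

\section{Proof Overview}\label{sec:overview}

The proof has five steps.
\begin{enumerate}
\item Let $g$ be a polynomial of degree $d$ with no zero on $\bits^N$, and let $m\approx\frac N2(1-a)$. The shifts of $g$ by monomials of degree at most $m-d$ span a $1-O(ad)$ fraction of the dimension of all polynomials of degree at most $m$. From the orthogonal projection onto this span we obtain a weight $\omega$, close to $1$ on average, such that $\omega f/g$ has exponentially decaying Fourier coefficients for every $f$ of degree $d$.
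\item Take $f=1$ and $g=p-\mathrm it$ with $t>0$, and truncate. This gives a polynomial $q$ of low degree with $(p-\mathrm it)q\approx1$ in $L^2$. The same approximation then holds under any $k$-wise independent distribution, so such a distribution nearly preserves $\E[1/(p-\mathrm it)]$. Integrating over $t$ recovers the sign of $p$ and proves Theorem~\ref{thm:margin}.
\item We use Step 1 again to analyze a random restriction that leaves a set $G$ of density $(\eps/d)^{O(1)}$ alive. For most $x$ and $G$, the norm of $p$ on the resulting subcube is at most $2|p(x)|$. So $p$ has a margin \emph{locally}, even when it has none globally.
\item The generator assigns the variables in rounds, each on a set much sparser than $G$. In each round, a shallow decision tree queries the variables of leading monomials until the local scale of $p$ is known up to a constant factor. At its leaves Theorem~\ref{thm:margin} applies. The local margin shrinks by only a constant factor per round, which we can afford.
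\item Finally, we hash the $n$ variables to $(d/\eps)^{O(d)}$ variables. The exponential cost of the regularity lemma appears only here, and only under a logarithm.
\end{enumerate}

\noindent{\bf Comparison to~\cite{KS14}.} Kumar and Saraf prove depth 4 lower bounds with the projected shifted partial derivatives of Kayal et al.~\cite{KLSS14}. They shift by multilinear monomials of degree $m=\frac N2(1-o(1))$. At that degree, raising the degree by $d$ enlarges the ambient space by a factor of only about $((N-m)/m)^d$. Step 1 is this idea in the range where the factor is close to $1$, with the relation $x_i^2=1$ in place of $x_i^2=0$. We also follow their plan of treating a well behaved case by the dimension count and reaching it by random restrictions. We do not need their inclusion-exclusion estimates, because our shifts are linearly independent.

\medskip
\noindent{\bf Comparison to~\cite{OAI26,Gre26}.} Dimension counts near the middle degree of the cube go back to Smolensky~\cite{Smo87}. The idea of drawing analytic conclusions from orthogonal projections onto weighted spaces of low degree polynomials comes from the recent proof of the asymptotic Gotsman--Linial conjecture~\cite{OAI26}. The closest statement to Step 1 is the bound on the total influence of rational functions presented by Grebennikov~\cite{Gre26}. An influence bound gives polynomial decay of the Fourier tail. We need exponential decay, since $1/g$ can be exponentially large.

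\medskip
\noindent{\bf Comparison to earlier generators.} Step 3 is a Boolean counterpart of the local concentration theorems for Gaussian polynomials in~\cite{Kan11b,OST20,KM22}. The Boolean restriction lemma of Kabanets, Kane and Lu~\cite{KKL17} loses factors that are at least exponential in $d$. Step 4 uses the iterated restrictions of Ajtai and Wigderson~\cite{AW85}. Its decision tree is modelled on the switching lemma~\cite{Has86}, and we derandomize it by fooling a DNF, in the manner of Trevisan and Xue~\cite{TX13}. Hashing was combined with regularity in~\cite{MZ13}.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Polynomials on the cube:} We identify a function $u:\bits^n\to\mathbb C$ with its multilinear expansion $\sum_S\hat u(S)x^S$, where $x^S=\prod_{i\in S}x_i$. Norms and inner products refer to the uniform probability measure. We write $\partial_Tu=\sum_{S\supseteq T}\hat u(S)x^{S\setminus T}$. The words \emph{positive} and \emph{nowhere zero} refer to values on the cube.

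Subtracting a small positive constant from $p$ makes it nowhere zero without changing its PTF. Considering both $p$ and $-p$ then gives the following.

\begin{obs}\label{obs:onesided}
If $\Pr[p(X)>0]\ge\Pr[p(U)>0]-\eps$ for every nowhere zero real $p$ of degree at most $d$, then $X$ $\eps$-fools all PTFs of degree $d$.
\end{obs}

\noindent{\bf Random restrictions:} A \emph{$\delta$-random set} contains each element of $[n]$ independently with probability $\delta$. For $G\subseteq[n]$, let $u_{G,x}$ be the function on $\bits^G$ obtained from $u$ by fixing the variables outside $G$ according to $x$. Let $\A_Gu(x)$ be the mean of $u_{G,x}$. The operator $\A_G$ preserves positivity and does not increase the degree, and $\A_G\A_H=\A_{G\cup H}$. For $T\subseteq G$, Parseval's identity gives
\begin{equation}\label{eq:restrict}
\E_x\,|\widehat{u_{G,x}}(T)|^2=\sum_{S:\,S\cap G=T}|\hat u(S)|^2 .
\end{equation}

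\noindent{\bf Bounded independence:} A random string is \emph{$k$-wise independent} if every set of at most $k$ of its coordinates is uniformly distributed. Such a string of length $n$ can be sampled in polynomial time from $O(k\log n)$ bits. After conditioning on $j\le k$ coordinates, the others are $(k-j)$-wise independent.

\begin{thm}[Bazzi~\cite{Baz09}]\label{thm:bazzi}
A DNF with $M$ terms is $\gamma$-fooled by every $k$-wise independent distribution, for some $k=O(\log^2(M/\gamma))$.
\end{thm}

\noindent{\bf Hypercontractivity:} We use three standard inequalities for $u$ of degree at most $d$; see~\cite[Chapter 9]{OD14}. For $r\ge2$ and $0\le\rho\le1$,
\begin{equation}\label{eq:hyper}
\|u\|_r\le(r-1)^{d/2}\|u\|_2,\qquad
\sum_S\rho^{|S|}|\hat u(S)|^2\le\|u\|_{1+\rho}^2,\qquad
\|u\|_2\le e^d\|u\|_1 .
\end{equation}
They also hold for complex $u$, since the noise operator has a nonnegative kernel.

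\begin{lem}\label{lem:positive}
If $g$ is positive and has degree at most $d$, then $\sum_Sd^{-|S|}\hat g(S)^2\le e^4(\E g)^2$.
\end{lem}
\begin{proof}
Let $\rho=1/d$ and $\theta=2\rho/(1+\rho)\le2/d$. By H\"older's inequality and~\eqref{eq:hyper},
$\|g\|_{1+\rho}\le\|g\|_1^{1-\theta}\|g\|_2^\theta\le e^2\|g\|_1=e^2\E g$. Now apply the second inequality of~\eqref{eq:hyper}.
\end{proof}

\noindent{\bf Binomial estimates:} Let $D_m=\sum_{j\le m}\binom Nj$. The next lemma is proved in Appendix~\ref{app:ball}.

\begin{lem}\label{lem:ball}
Fix $d$ and $0<a<1$. Let $N$ be sufficiently large and $m=\lfloor\frac N2(1-a)\rfloor$.
\begin{enumerate}
\item $D_{m-d}/D_m\ge1-3ad$.
\item For every $S\subseteq[N]$, at most $2e^{-a^2|S|/8}D_m$ ordered pairs $(R,R')$ of subsets of $[N]$ satisfy $|R|,|R'|\le m$ and $R\triangle R'=S$.
\end{enumerate}
\end{lem}

\noindent{\bf Regularity:} For a leaf $\rho$ of a decision tree, $p_\rho$ denotes the restriction of $p$ to that leaf. The following consequence of known results is derived in Appendix~\ref{app:reg}. It is used only in Section~\ref{sec:reduce}.

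\begin{lem}\label{lem:reg}
There are $\Delta=(2d/\eps)^{O(d)}$ and $\tau=(2d/\eps)^{-O(d)}$, with $\tau\le1/2$, such that every nowhere zero real $p$ of degree at most $d$ has a decision tree of depth at most $\Delta$ with
\[
\Pr_x\big[\,|p(x)|\le\tau\|p_{\rho(x)}\|_2\,\big]\le\eps .
\]
Here $x$ is uniform and $\rho(x)$ is the leaf it reaches.
\end{lem}

\section{Upper bound on the Fourier tail of a rational function}\label{sec:tail}

A bounded quotient of two polynomials of low degree can have a slowly decaying Fourier tail. We show that damping it by a weight close to $1$ makes the decay exponential.

\begin{lem}\label{lem:smooth}
Let $g:\bits^n\to\mathbb C$ be nowhere zero and of degree at most $d$, and let $0<a<1$. There is $\omega:\bits^n\to[0,1]$ with $\E\,\omega\ge1-3ad$ such that, for every $f$ of degree at most $d$, the function $v=\omega f/g$ satisfies
\[
\sum_Se^{a^2|S|/8}\,|\hat v(S)|^2\ \le\ 2\,\|f/g\|_\infty^2 .
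\]
\end{lem}

\begin{proof}
Add dummy variables so that the total number $N$ is large enough for Lemma~\ref{lem:ball}. It suffices to find $\omega$ on $\bits^N$. Indeed, averaging $\omega$ over the dummy variables keeps it in $[0,1]$, preserves its mean, and only deletes Fourier coefficients of $v$.

Let $m$ be as in Lemma~\ref{lem:ball}, and let $P_j$ be the space of complex functions of degree at most $j$. Consider the space of shifts
\[
V=g\cdot P_{m-d}\subseteq P_m .
\]
Since $g$ is nowhere zero, $\dim V=D_{m-d}$. Choose an orthonormal basis $(\psi_l)$ of $V$, and set
\[
\omega=\frac1{D_m}\sum_l|\psi_l|^2 .
\]
Then $\E\,\omega=D_{m-d}/D_m\ge1-3ad$. At any point $x$, the sum of squared absolute values over an orthonormal basis of $P_m$ does not depend on the basis, and for the monomial basis it equals $D_m$. Extending $(\psi_l)$ to an orthonormal basis of $P_m$ shows that $\omega\le1$.

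Now let $M=\|f/g\|_\infty$ and $\phi_l=(f/g)\psi_l$. As $\psi_l$ is a shift of $g$, we have $\phi_l\in f\cdot P_{m-d}\subseteq P_m$. Also $\|\phi_l\|_2\le M$. For $|R|,|R'|\le m$, put
\[
c_{R,R'}=\sum_l\hat\phi_l(R)\,\overline{\hat\psi_l(R')} .
\]
Orthonormality of the $\psi_l$ gives $\sum_{R,R'}|c_{R,R'}|^2=\sum_l\|\phi_l\|_2^2\le M^2D_m$. Since $v=D_m^{-1}\sum_l\phi_l\overline{\psi_l}$, we have
\[
\hat v(S)=\frac1{D_m}\sum_{R\triangle R'=S}c_{R,R'} .
\]
By Cauchy--Schwarz and the second part of Lemma~\ref{lem:ball},
\[
e^{a^2|S|/8}\,|\hat v(S)|^2\le\frac2{D_m}\sum_{R\triangle R'=S}|c_{R,R'}|^2 .
\]
Summing over $S$ completes the proof.
\end{proof}

\section{Bounded independence for polynomials with a margin}\label{sec:margin}

\subsection{Approximate inverses}

\begin{lem}\label{lem:inverse}
Let $g:\bits^n\to\mathbb C$ be nowhere zero and of degree at most $d$, with $\|g\|_2\le W\min_x|g(x)|$. For every $0<\gamma\le1/2$ there is a polynomial $q$ with $\|gq-1\|_2\le\gamma$, of degree at most
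\[
\ell=O\!\left(d^2\gamma^{-4}\big(d\ln(2d/\gamma)+\ln W\big)\right).
\]
\end{lem}

\begin{proof}
Scale $g$ so that $\min|g|=1$. Apply Lemma~\ref{lem:smooth} with $a=\gamma^2/(12d)$ and $f=1$. Then $v=\omega/g$ satisfies
\[
\|gv-1\|_2^2=\E(1-\omega)^2\le3ad=\gamma^2/4 .
\]
Let $v_j$ be the homogeneous part of $v$ of degree $j$, so that $\|v_j\|_2\le\sqrt2\,e^{-a^2j/16}$. For $j\ge1$, H\"older's inequality and~\eqref{eq:hyper} give
\[
\|gv_j\|_2\le\|g\|_{2j+2}\,\|v_j\|_{2+2/j}
\le(2j+1)^{d/2}W\,(1+2/j)^{j/2}\|v_j\|_2
\le4W(2j+1)^{d/2}e^{-a^2j/16}.
\]
Let $\ell=\lceil Ca^{-2}(d\ln(2d/a)+\ln W)\rceil$ for a large absolute constant $C$. For $j>\ell$ we have $(2j+1)^{d/2}\le e^{a^2j/32}$. Hence
\[
\sum_{j>\ell}\|gv_j\|_2\le128\,Wa^{-2}e^{-a^2\ell/32}\le\gamma/2 ,
\]
and we may take $q=\sum_{j\le\ell}v_j$.
\end{proof}

\subsection{Wrapping up the proof}

\begin{proof}[Proof of Theorem~\ref{thm:margin}]
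Set
\[
y=p-\tau/2,\qquad t_0=\eps\tau/4,\qquad t_1=4/\eps,\qquad\gamma=\eps/(6\Lambda).
\]
Then $\|y\|_2\le5/4$ and $\ln(t_1/t_0)\le3\Lambda$.

Fix $t\in[t_0,t_1]$ and let $g=y-\mathrm it$. Since $|g|\ge t$, Lemma~\ref{lem:inverse} applies with $W=1+5/(\eps\tau)$. We have $\ln W=O(\Lambda)$. Also $d\ln(2d/\gamma)=O(\Lambda)$, because $d\ln\Lambda\le d\ln d+\Lambda$. So the lemma gives a polynomial $q$ of degree at most $\ell=O(d^2\Lambda^5/\eps^4)$. We take $k(d,\eps,\tau)=2(\ell+d)$.

The polynomials $q$, $y^2$ and $|gq-1|^2$ have the same means under $X$ as under $U$. Since $|q-1/g|\le|gq-1|/t$, the mean of $1/g$ is within $\gamma/t$ of the mean of $q$ under both distributions. Therefore
\begin{equation}\label{eq:resolvent}
\left|\E\frac1{y(X)-\mathrm it}-\E\frac1{y(U)-\mathrm it}\right|\le\frac{2\gamma}t\qquad(t_0\le t\le t_1).
\end{equation}

Consider the smoothed threshold function
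\[
F=\frac12+\frac1\pi\arctan\frac y{t_0}
=\frac12+\frac1\pi\arctan\frac y{t_1}+\frac1\pi\int_{t_0}^{t_1}\operatorname{Re}\frac1{y-\mathrm it}\,dt .
\]
Under either distribution, $\E|\arctan(y/t_1)|\le5\eps/16$. Together with~\eqref{eq:resolvent}, this gives
\[
|\E F(X)-\E F(U)|\le\frac1\pi\left(\frac{5\eps}8+2\gamma\ln\frac{t_1}{t_0}\right)\le\frac{13\eps}{8\pi}.
\]
We have $0\le F\le 1$. When $|y|\ge\tau/2$, the value of $F$ is within $2t_0/(\pi\tau)=\eps/(2\pi)$ of $\mathbf 1[y>0]$. So at every point,
\[
\mathbf 1[p>\tau]-\frac\eps{2\pi}\ \le\ F\ \le\ \mathbf 1[p>0]+\frac\eps{2\pi}.
\]
The total error is at most $21\eps/(8\pi)<\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weights}]
Apply Theorem~\ref{thm:margin} to both of $\pm(p-\frac12)/(W+1)$, with $\tau=1/(4(W+1))$. Neither polynomial takes a value in $[-\tau,\tau]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
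We may assume that $\E[p(Y)^2]=1$. We first show that the polynomials $g=p-\tau/2-\mathrm it$ above also have approximate inverses under the Gaussian measure.

Let $Y^{(M)}$ have independent coordinates, each a sum of $M$ uniform signs divided by $\sqrt M$. Its moments converge to those of $Y$. For large $M$, Lemma~\ref{lem:inverse} applies to $g(Y^{(M)})$ as a function of the $nM$ signs, with $2W$ in place of $W$. Average the resulting $q$ over permutations of the signs within each of the $n$ blocks. By convexity this does not increase $\|gq-1\|_2$, and it makes $q$ a polynomial of degree at most $\ell$ in $Y^{(M)}$. Thus
\[
\min_{\deg q\le\ell}\E\,|g(Y^{(M)})q(Y^{(M)})-1|^2\le\gamma^2 .
\]
This is a least squares problem of fixed dimension whose data converge as $M\to\infty$. The limiting Gram matrix is positive definite. So the minima converge, and the same bound holds for $Y$.

The rest of the proof of Theorem~\ref{thm:margin} used only equality of moments, so it applies with $Y$ in place of $U$. By the Carbery--Wright inequality~\cite{CW01}, $\Pr[|p(Y)|\le\tau]\le Cd\tau^{1/d}$ for an absolute constant $C\ge1$. Taking $\tau=(\eps/(Cd))^d$ and considering $p$ and $-p$ gives error at most $2\eps$. Finally, replace $\eps$ by $\eps/2$.
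\end{proof}

\section{A generator with a polylogarithmic seed}\label{sec:gen}

In this section we remove the margin, at the cost of some factors of $\log n$.

\begin{thm}\label{thm:polylog}
There is a generator, computable in time polynomial in $n$, $d$ and $1/\eps$, that $\eps$-fools all PTFs of degree $d$ on $\bits^n$ and has seed length $(d\log n/\eps)^{O(1)}$.
\end{thm}

For the analysis, fix a nowhere zero real polynomial $p$ of degree at most $d$.

\subsection{Leading monomials and the local scale}

Let $w=10n$. For a nonzero polynomial $q$ in at most $n$ variables, let
\[
\|q\|_*=\max_Tw^{|T|}|\hat q(T)| .
\]
A monomial $x^T$ attaining this maximum is called a \emph{leading monomial} of $q$. For $G\subseteq[n]$, the \emph{local scale} of $p$ at $x$ is
\[
\mu_G(x)=\max_{T\subseteq G}w^{|T|}|\partial_Tp(x)| .
\]
It is nondecreasing in $G$, and $\mu_G(x)\ge|p(x)|>0$. The weight $w$ is chosen so that coefficients approximate derivatives everywhere on the cube.

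\begin{lem}\label{lem:lead}
For every $T$ and every point $z$ of the cube, $w^{|T|}|\partial_Tq(z)-\hat q(T)|\le\|q\|_*/8$.
\end{lem}
\begin{proof}
The left side is at most $\sum_{S\supsetneq T}w^{|T|-|S|}\|q\|_*\le((1+1/w)^n-1)\|q\|_*$, and $e^{1/10}-1<1/8$.
\end{proof}

\subsection{Choice of parameters}

\begin{enumerate}
\item $\delta=(\eps/(1200d))^6$. (The density of the set $G$, which appears only in the analysis.)
\item $\beta$ is a power of $1/2$ with $\delta/(4d)\le\beta\le\delta/(2d)$. (The density of the set chosen in one round.)
\item $L=\lceil\beta^{-1}\ln(4n/\eps)\rceil$. (The number of rounds.)
\item $\gamma=\eps/(8L)$. (One round will cost an error of $3\gamma$.)
\item $r=\lceil\log_2(1/\gamma)\rceil$. (The number of stages in each decision tree.)
\item $\tau_j=8^{-j}/(3w^d)$ for $0\le j\le L$. (The local margin after $j$ rounds.)
\item $k$ is the least integer that is at least $dr+k(d,\gamma,\tau_L/16)$, at least $\log_2(1/\beta)$, and large enough for Theorem~\ref{thm:bazzi} with $M=(n+1)^{dr}$ and error $\gamma$. (The amount of independence.)
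\end{enumerate}
Since $\ln(1/\tau_L)=O(L+d\log n)$, both $L$ and $k$ are $(d\log n/\eps)^{O(1)}$.

\medskip
\noindent{\bf The generator:} Independently for $j=1,\dots,L$, sample a $k$-wise independent string $Z_j\in\bits^n$ and, independently of it, a set $B_j\subseteq[n]$. To sample $B_j$, take a $k$-wise independent string made of $n$ blocks of $\log_2(1/\beta)$ bits, and put $i$ in $B_j$ if every bit of block $i$ is $1$. Output bit $i$ is $Z_j(i)$ for the least $j$ with $i\in B_j$, and is $1$ if there is no such $j$. The seed length is $O(Lk\log(n/\beta))$.

\subsection{Effect of random restrictions on the polynomial}

The following theorem says that a positive polynomial is usually close, in ratio, to its mean over a random subcube. It makes no assumption on the coefficients or on $n$. We prove it in Section~\ref{sec:calc}.

\begin{thm}\label{thm:restriction}
Let $g$ be positive and of degree at most $d$, and let $0<\delta<1$ be arbitrary. For uniform $x$ and an independent $\delta$-random set $G$,
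\[
\E_{x,G}\ \frac{|\A_Gg(x)-g(x)|}{\A_Gg(x)+g(x)}\ \le\ 80\,d\,\delta^{1/6}.
\]
\end{thm}

For the rest of this section, $G$ is a $\delta$-random set for the value of $\delta$ chosen above, independent of everything else.

\begin{cor}\label{cor:start}
$\Pr[p(U)>\tau_0\,\mu_G(U)]\ge\Pr[p(U)>0]-\eps/4$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:restriction} to $g=p^2$, which has degree at most $2d$. If $\A_Gg(x)\ge4g(x)$, the ratio in the theorem is at least $3/5$. This has probability at most $\frac53\cdot160\,d\,\delta^{1/6}\le\eps/4$. Otherwise $q=p_{G,x}$ satisfies $\|q\|_2<2|p(x)|$, and Lemma~\ref{lem:lead} gives
\[
\mu_G(x)\le\tfrac98\|q\|_*\le\tfrac98w^d\|q\|_2<3w^d|p(x)| .\qedhere
\]
\end{proof}

\subsection{Effect of one round of the generator}

\begin{define}
A triple $(x,G,B)$ is \emph{deep} if there are $r$ pairwise disjoint sets $V_1,\dots,V_r\subseteq B$, each of size at most $d$, such that $\mu_{G\cup V_s}(x)>\mu_G(x)$ for every $s$.
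\end{define}

The next lemma is also proved in Section~\ref{sec:calc}.

\begin{lem}\label{lem:deep}
For every fixed $x$ and every $j$, the triple $(x,G,B_j)$ is deep with probability at most $2\gamma$.
\end{lem}

We now show that, apart from deep triples, one round preserves the local margin up to a constant factor.

\begin{lem}\label{lem:round}
Fix $1\le j\le L$, sets $G$ and $B'\subseteq B$, and values for the variables outside $B'$. Complete these values to a string $x$ using uniform bits on $B'$, and to a string $x'$ using $k$-wise independent bits on $B'$. Then
\[
\Pr[p(x')>\tau_j\mu_G(x')]\ \ge\ \Pr[p(x)>\tau_{j-1}\mu_G(x)]-\Pr[(x,G,B)\text{ is deep}]-\gamma .
\]
\end{lem}

\begin{proof}
We build a decision tree on the variables in $B'\setminus G$, in stages. Suppose that the set $J$ has been queried so far. Let $q$ be the polynomial in the variables $(G\cup B')\setminus J$ obtained from $p$ by substituting the known values of all other variables. All variables of $G$ are left free in $q$, including those outside $B'$.

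Call the current node \emph{settled} if some $T\subseteq G$ has $w^{|T|}|\hat q(T)|\ge\|q\|_*/2$. At a settled node we stop. Otherwise we choose a leading monomial $x^{T^*}$ of $q$ and query the set $V=T^*\setminus G$, which is nonempty and has size at most $d$. We also stop after $r$ stages, so the depth is at most $dr$.

Let $z$ be an input that passes through an unsettled node. By Lemma~\ref{lem:lead},
\[
\mu_G(z)\le\tfrac58\|q\|_*<\tfrac78\|q\|_*\le\mu_{G\cup V}(z).
\]
The sets queried in different stages are disjoint. So if $x$ ends at an unsettled leaf, then $(x,G,B)$ is deep.

Now fix a settled leaf. Write $\tau=\tau_{j-1}$, and scale $p$ so that $\|q\|_*=1$ at this leaf. By Lemma~\ref{lem:lead}, every input $z$ reaching the leaf satisfies
\begin{equation}\label{eq:settled}
\tfrac38\le\mu_G(z)\le\tfrac98,\qquad|p(z)|\le\tfrac98 .
\end{equation}
The strings $x$ and $x'$ reach the leaf with the same probability. Conditioned on reaching it, the remaining bits of $x'$ on $B'$ are $(k-dr)$-wise independent. As a polynomial in these bits, $(p-\tau/4)/2$ has norm at most $1$. Apply Theorem~\ref{thm:margin} to it, with error $\gamma$ and margin $\tau_L/16\le\tau/16$. This gives
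\[
\Pr[p(x')>\tau/4\mid\text{leaf}]\ \ge\ \Pr[p(x)>3\tau/8\mid\text{leaf}]-\gamma .
\]
By~\eqref{eq:settled}, $p(x)>\tau\mu_G(x)$ implies $p(x)>3\tau/8$, and $p(x')>\tau/4$ implies $p(x')>(\tau/8)\mu_G(x')$. Summing over the settled leaves proves the lemma.
\end{proof}

\subsection{Wrapping up the proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
For $0\le j\le L$, let $X_j$ agree with the output of the generator on $B_1\cup\dots\cup B_j$, and with an independent uniform string $U$ elsewhere. Let
\[
\pi_j=\Pr[p(X_j)>\tau_j\mu_G(X_j)] .
\]
By Corollary~\ref{cor:start}, $\pi_0\ge\Pr[p(U)>0]-\eps/4$.

For $j\ge1$, the strings $X_{j-1}$ and $X_j$ differ only on $B'=B_j\setminus(B_1\cup\dots\cup B_{j-1})$. Condition on $G$, on $B_1,\dots,B_j$, on $Z_1,\dots,Z_{j-1}$, and on the bits of $U$ outside $B'$. Apply Lemma~\ref{lem:round} with $B=B_j$, and average over the conditioning. The string $X_{j-1}$ is independent of the pair $(G,B_j)$. So by Lemma~\ref{lem:deep}, the triple $(X_{j-1},G,B_j)$ is deep with probability at most $2\gamma$. Hence $\pi_j\ge\pi_{j-1}-3\gamma$, and
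\[
\Pr[p(X_L)>0]\ \ge\ \pi_L\ \ge\ \Pr[p(U)>0]-\eps/4-3\eps/8 .
\]
The sets $B_j$ fail to cover $[n]$ with probability at most $n(1-\beta)^L\le\eps/4$. When they do cover it, $X_L$ is the output of the generator. Observation~\ref{obs:onesided} completes the proof.
\end{proof}

\section{Calculations for random restrictions}\label{sec:calc}

Here we prove Theorem~\ref{thm:restriction} and Lemma~\ref{lem:deep}. In the first two subsections, $\delta\in(0,1)$ is arbitrary.

\subsection{Averaging a numerator and a denominator}

\begin{lem}\label{lem:ratio}
Let $f$ and $g$ be real polynomials of degree at most $d$, with $g$ positive and $|f|\le g$. For uniform $x$ and an independent $\delta$-random set $G$,
\[
\E_{x,G}\left|\frac{\A_Gf}{\A_Gg}-\frac fg\right|\le70\,d\,\delta^{1/4}.
\]
\end{lem}

\begin{proof}
The left side is at most $2$, so we may assume that $d\sqrt\delta\le1/8$. Let $a=\delta^{1/4}$ and $\eta=a^2/8$, so that $d\delta\le\eta$. Take $\omega$ from Lemma~\ref{lem:smooth} and let $v=\omega f/g$. Using the numerators $f$ and $g$ in that lemma, both $u=v$ and $u=\omega$ satisfy $\sum_Se^{\eta|S|}\hat u(S)^2\le2$.

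For these two functions, define $\Gamma_u=\Gamma_u(G,x)\ge0$ by
\[
\Gamma_u^2=\sum_{\emptyset\ne T\subseteq G}d^{|T|}\,\widehat{u_{G,x}}(T)^2 .
\]
By~\eqref{eq:restrict},
\[
\E\,\Gamma_u^2=\sum_S\big((1-\delta+d\delta)^{|S|}-(1-\delta)^{|S|}\big)\hat u(S)^2
\le\sum_S\big(e^{d\delta|S|}-1\big)\hat u(S)^2 .
\]
By convexity, $e^{d\delta s}-1\le(d\delta/\eta)(e^{\eta s}-1)$. Hence
\begin{equation}\label{eq:Gamma}
\E\,\Gamma_u^2\le2d\delta/\eta=16\,d\sqrt\delta .
\end{equation}

Next, Cauchy--Schwarz and Lemma~\ref{lem:positive}, applied to $g_{G,x}$, give
\[
|\A_G(ug)-\A_Gu\cdot\A_Gg|
=\Big|\sum_{\emptyset\ne T\subseteq G}\widehat{u_{G,x}}(T)\,\widehat{g_{G,x}}(T)\Big|
\le e^2\,\Gamma_u\,\A_Gg .
\]
We also have $|f-vg|\le(1-\omega)g$ at every point. Apply $\A_G$ to this inequality and use the last estimate for both $v$ and $\omega$. We obtain
\[
\left|\frac{\A_Gf}{\A_Gg}-\A_Gv\right|\le(1-\A_G\omega)+e^2(\Gamma_\omega+\Gamma_v).
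\]
Finally, $\E(\A_Gv-v)^2\le\E\,\Gamma_v^2$ and $|v-f/g|\le1-\omega$. By the triangle inequality and~\eqref{eq:Gamma}, the expectation in the lemma is at most
\[
6ad+(2e^2+1)\cdot4\sqrt d\,\delta^{1/4}\le70\,d\,\delta^{1/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:restriction}}

The idea is to average further over a denser set $H$, after which the contribution of $G$ is easy to control. We may assume that $d\delta^{1/3}\le1$, since otherwise the claimed bound exceeds $1$.

Let $H$ be an independent $\delta^{2/3}$-random set, and let $K=G\cup H$. For each fixed $G$, apply Lemma~\ref{lem:ratio} with numerator $\A_Gg-g$, denominator $\A_Gg+g$ and random set $H$. This gives
\begin{equation}\label{eq:twoscales}
\E\,\frac{|\A_Gg-g|}{\A_Gg+g}\ \le\ 70\,d\,\delta^{1/6}+\E\,\frac{|\A_Kg-\A_Hg|}{\A_Kg+\A_Hg}.
\end{equation}

Condition on $K$ and on the bits of $x$ outside $K$. This fixes $g_{K,x}$ and its mean $\A_Kg$. The elements of $K$ now lie outside $H$ independently, each with the same probability $\rho\le\delta/\delta^{2/3}=\delta^{1/3}$. We have
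\[
\A_Hg-\A_Kg=\sum_{\emptyset\ne T\subseteq K\setminus H}\widehat{g_{K,x}}(T)\,x^T .
\]
Since $\rho d\le1$, Lemma~\ref{lem:positive} bounds the conditional second moment of this difference by
\[
\sum_{T\ne\emptyset}\rho^{|T|}\,\widehat{g_{K,x}}(T)^2\le\rho d\,e^4(\A_Kg)^2 .
\]
So the last term of~\eqref{eq:twoscales} is at most $e^2\sqrt d\,\delta^{1/6}$, and the theorem follows.\qed

\subsection{Proof of Lemma~\ref{lem:deep}}

Fix $x$. We first replace $B_j$ by a truly $\beta$-random set $B$, independent of $G$. Condition on $H=G\cup B$. The elements of $H$ then lie outside $G$ independently, each with probability at most $\beta/\delta\le1/(2d)$.

For each $H'\subseteq H$, fix a set $T(H')\subseteq H'$ attaining the maximum in the definition of $\mu_{H'}(x)$. This maximum is positive, so $|T(H')|\le d$. Call $(i_1,\dots,i_r)$ a \emph{chain} if
\[
i_s\in T(H\setminus\{i_1,\dots,i_{s-1}\})\qquad\text{for all } s\le r.
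\]
There are at most $d^r$ chains. Each has $r$ distinct elements, and the collection of chains depends only on $x$ and $H$.

We claim that if $(x,G,B)$ is deep, then some chain is disjoint from $G$. Suppose that $i_1,\dots,i_{s-1}\notin G$ have been chosen, where $s\le r$. One of the $r$ disjoint sets in the definition of a deep triple, say $V$, avoids all of them. Then $H'=H\setminus\{i_1,\dots,i_{s-1}\}$ contains $G\cup V$, so $\mu_{H'}(x)>\mu_G(x)$. Hence $T(H')\not\subseteq G$, and we can choose $i_s\in T(H')\setminus G$. This proves the claim. By the union bound,
\[
\Pr[(x,G,B)\text{ is deep}]\le d^r(2d)^{-r}\le\gamma .
\]

For fixed $x$ and $G$, being deep is a monotone DNF in the events $i\in B$, with at most $(n+1)^{dr}$ terms. Each event $i\in B_j$ is an AND of bits of the string that defines $B_j$. So being deep is a DNF in those bits, with the same number of terms. By Theorem~\ref{thm:bazzi}, passing from $B$ to $B_j$ changes its probability by at most $\gamma$.\qed

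\section{Reducing the number of variables}\label{sec:reduce}

Let $\Delta$ and $\tau$ be as in Lemma~\ref{lem:reg}. In this section, we set
\[
k=k(d,\eps,\tau)=O(d^7\eps^{-4}\log^5(2d/\eps)),
\]
and we let $n'$ be the least power of two that is at least $\Delta^2/\eps$.

\begin{lem}\label{lem:hash}
Let $h:[n]\to[n']$ be a pairwise independent hash function, let $s\in\bits^n$ be $2k$-wise independent, and let $y\in\bits^{n'}$ be uniform, the three being independent. Then the string $X$ given by $X_i=s_iy_{h(i)}$ $3\eps$-fools all PTFs of degree $d$.
\end{lem}

\begin{proof}
Let $p$ be nowhere zero, and take its decision tree from Lemma~\ref{lem:reg}. Fix a leaf $\rho$, which assigns values $\rho_j$ to the variables $j$ in some set $J$. With probability at least $1-\eps$, the function $h$ is injective on $J$. Fix such an $h$.

The string $X$ reaches $\rho$ exactly when $y_{h(j)}=s_j\rho_j$ for all $j\in J$. This event has probability $2^{-|J|}$ for every value of $s$ and of the bits of $y$ outside $h(J)$. Condition on the event and on those bits. The distribution of $s$ is unchanged. For $i\notin J$, the bit $X_i$ is now, up to a fixed sign, either $s_i$ or $s_is_j$ for one fixed $j\in J$.

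So for a nonempty set $I$ disjoint from $J$, with $|I|\le k$, the product $X^I$ is, up to sign, a product of at least one and at most $2k$ distinct bits of $s$. Its mean is zero. Thus the bits of $X$ outside $J$ are $k$-wise independent. By Theorem~\ref{thm:margin}, the conditional probability that $p(X)>0$ is at least $\pi_\rho-\eps$, where $\pi_\rho$ is the probability that $p_\rho>\tau\|p_\rho\|_2$ on a uniform input.

It follows that $X$ reaches $\rho$ and has $p(X)>0$ with probability at least $2^{-|J|}(\pi_\rho-2\eps)$. Summing over the leaves and using Lemma~\ref{lem:reg} gives $\Pr[p(X)>0]\ge\Pr[p(U)>0]-3\eps$. Now apply Observation~\ref{obs:onesided}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\log n'=O(d\log(2d/\eps))$. If $n\le n'$, Theorem~\ref{thm:polylog} already gives seed length $(d/\eps)^{O(1)}$.

Otherwise, use the string of Lemma~\ref{lem:hash}, but draw $y$ from the generator of Theorem~\ref{thm:polylog} on $n'$ variables. For fixed $h$ and $s$, the value $p(X)$ is a polynomial of degree at most $d$ in $y$, so this adds at most $\eps$ to the error. Sampling $h$ and $s$ takes $O(k\log n)$ bits, and sampling $y$ takes $(d/\eps)^{O(1)}$ bits. The total error is at most $4\eps$, and replacing $\eps$ by $\eps/4$ proves the theorem.
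\end{proof}

\section{Open problems}\label{sec:open}

For Boolean inputs and arbitrary coefficients, our generator uses more than bounded independence. We do not know whether every $(d/\eps)^{O(1)}$-wise independent distribution fools all PTFs of degree $d$, that is, whether the dependence on $W$ in Corollary~\ref{cor:weights} can be removed.

Our seed length is polynomial in $1/\eps$. This comes from Lemma~\ref{lem:smooth}, where damping by $O(ad)$ buys a decay rate of order $a^2$. Is there an explicit generator with seed length polynomial in $d$ and $\log(n/\eps)$?

\appendix

\section{Proof of Lemma~\ref{lem:ball}}\label{app:ball}

Let $\lambda=(1-a)/(1+a)$, so that $1-2a\le\lambda\le e^{-2a}$. For $1\le j\le m$,
\begin{equation}\label{eq:binom}
\binom N{j-1}\Big/\binom Nj=\frac j{N-j+1}\le\lambda .
\end{equation}
For each fixed $i$, the ratio $\binom N{m-i}/\binom Nm$ is at most $\lambda^i$ and tends to $\lambda^i$ as $N\to\infty$. By dominated convergence, $D_{m-d}/D_m\to\lambda^d\ge1-2ad$. This proves the first part.

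For the second part, let $s=|S|$, and let $R$ be uniform among the sets of size at most $m$. We must bound $\Pr[|R\triangle S|\le m]$. Since $|R\triangle S|=|R|+s-2|R\cap S|$, this event implies that
\[
|R|\le m-as/2\qquad\text{or}\qquad|R\cap S|\ge s/2-as/4 .
\]
By~\eqref{eq:binom}, $D_{m-i}\le\lambda^iD_m$, so the first case has probability at most $e^{-a^2s}$. Given $|R|$, the variable $|R\cap S|$ is hypergeometric with mean at most $(1-a)s/2$. By Hoeffding's inequality for sampling without replacement~\cite{Hoe63}, the second case has probability at most $e^{-2(a/4)^2s}=e^{-a^2s/8}$.\qed

\section{Proof of Lemma~\ref{lem:reg}}\label{app:reg}

Let $\xi=\eps/4$ and $\mathrm{Inf}_i(q)=\sum_{S\ni i}\hat q(S)^2$. Call $q$ \emph{$\theta$-regular} if $\max_i\mathrm{Inf}_i(q)\le\theta\sum_i\mathrm{Inf}_i(q)$. Call $q$ \emph{tight} if $\Var q\le(\E q)^2$ and $\Pr[|q|<|\E q|/2]\le\xi$. We use two facts about polynomials of degree at most $d$ from~\cite[Sections 3 and 4]{MNV16}, where they are derived from~\cite{CW01,MOO10,DSTW14}. Below, $C\ge1$ is an absolute constant.
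\begin{itemize}
\item If $q$ is nonconstant and $\theta$-regular, then for every $\alpha>0$,
\[
\Pr\big[|q|\le\alpha\sqrt{\Var q}\,\big]\le Cd\big(\alpha^{1/d}+\theta^{1/(4d+1)}\big).
\]
\item For $0<\theta<1/3$, every $p$ has a decision tree of depth $(2d)^{O(d)}(\theta\xi)^{-O(1)}$ such that, with probability at least $1-\xi$, the polynomial $p_{\rho(x)}$ is $\theta$-regular or tight.
\end{itemize}

Take $\alpha=(\xi/(Cd))^d$, $\theta=(\xi/(Cd))^{4d+1}$ and $\tau=\alpha\sqrt{\xi/5}\le1/3$. The depth and $\tau$ are then as required. Let $q$ be the polynomial at a leaf. It is nonzero because $p$ is nowhere zero.

If $q$ is tight, then $\tau\|q\|_2\le\sqrt2\,|\E q|/3<|\E q|/2$. So $\Pr[|q|\le\tau\|q\|_2]\le\xi$.

If $q$ is $\theta$-regular and not tight, then $\Var q>\xi(\E q)^2/4$, by Chebyshev's inequality. Hence $\Var q\ge\xi\|q\|_2^2/5$, and the first fact gives $\Pr[|q|\le\tau\|q\|_2]\le2\xi$.

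The remaining leaves have total probability at most $\xi$. So the probability in the lemma is at most $3\xi<\eps$.\qed

\end{document}
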